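\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\DB}{D_{\mathrm B}}
\newcommand{\rB}{r_{\mathrm B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{de}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{xmpl}{Example}
\numberwithin{equation}{section}

\title[Regularized tests for quantum state certification]{Regularized tests for instance-optimal quantum state certification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper uses regularization to test whether an unknown quantum state equals a given one. For every hypothesis state and every number of copies, the minimax separation radius is determined up to constants, both in trace distance and in Bures distance. One test attains both radii. The constants depend only on the error levels, and the dimension may be infinite. In trace distance the number of copies is governed by a Lorentz norm of the spectrum. This gives the quantum counterpart of the instance-optimal identity test of Valiant and Valiant, and it closes the logarithmic and polynomial gaps between the known bounds.
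\end{abstract}
\maketitle

\section{Introduction and motivation}\label{sec:intro}

Quantum state estimation has been studied in great detail. Often, however, one only wants to know whether a device prepares the state it was built for. This testing problem is called \emph{state certification}, and it is our subject. Let $H$ be a separable complex Hilbert space with $\dim H\ge2$. A state is a positive operator on $H$ of unit trace. We know a state $\sigma$, with eigenvalues $\lambda_1\ge\lambda_2\ge\dots$, and we receive $n$ copies $\rho^{\otimes n}$ of an unknown state $\rho$. We test
\begin{equation}\label{eq:problem}
H_0:\ \rho=\sigma\qquad\text{against}\qquad H_{1,r}:\ D(\rho,\sigma)\ge r .
\end{equation}
Here $D$ is the trace distance $\norm{\rho-\sigma}_1$ or the Bures distance $\DB$, given by
\[
\DB^2(\rho,\sigma)=2\bigl(1-F(\rho,\sigma)\bigr),\qquad F(\rho,\sigma)=\norm{\sqrt\rho\sqrt\sigma}_1 .
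\]

All measurements are allowed. A test is thus an operator $0\le\Phi\le I$ on $H^{\otimes n}$, and it rejects $H_0$ with probability $\tr[\rho^{\otimes n}\Phi]$. It has level $\alpha$ if $\tr[\sigma^{\otimes n}\Phi]\le\alpha$. Given a bound $\beta$ for the second kind error, its separation radius is
\[
r_D(\Phi,\beta)=\sup\bigl\{D(\rho,\sigma):\ \tr[\rho^{\otimes n}\Phi]<1-\beta\bigr\}.
\]
The minimax separation radius is the infimum of this quantity over all level-$\alpha$ tests. We denote it by $r_1$ for the trace distance and by $\rB$ for the Bures distance. It depends on $n$ and on the spectrum of $\sigma$, and the problem is to find this dependence.

For the worst $\sigma$ in dimension $d$ the answer is known. Separation $\epsilon$ in either distance takes of the order of $d/\epsilon^2$ copies, see \cite{CHW,OW} for lower bounds and \cite{BOW} for upper bounds. For an individual hypothesis, the classical problem in total variation was solved by Valiant and Valiant \cite{VV}, who found a truncated $\ell^{2/3}$ norm of the hypothesis. A formulation through separation radii is in \cite{CC}. The quantum question was studied in \cite{CLO,CHLL} for measurements of single copies.

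For unrestricted measurements, the best result we know is due to O'Donnell and Wadhwa \cite{OWa}. They bound the number of copies needed in trace distance, from above and from below, by $\epsilon^{-2}(\sum_i\sqrt{\lambda_i})^2$, where the smallest eigenvalues are left out of the sum. Two gaps remain. Both bounds hold only up to factors polylogarithmic in $d/\epsilon$. Moreover, the omitted mass is of order $\epsilon$ in the lower bound and of order $\epsilon^2$ in the upper bound, so the two can differ by a power of $\epsilon$.

The objective here is to determine the radii up to constants. We shall prove that
\begin{align}
r_1&\asymp\sum_{\lambda_i<1/n}\lambda_i+\frac1{\sqrt n}\Bigl(\sum_{\lambda_i\ge1/n}(i\lambda_i^2)^{1/3}\Bigr)^{3/4},\label{eq:main1}\\
\rB^2&\asymp\sum_{\lambda_i<1/n}\lambda_i+\frac1n\Bigl(\sum_{\lambda_i,\lambda_j\ge1/n}\frac{\lambda_i\lambda_j}{(\lambda_i+\lambda_j)^2}\Bigr)^{1/2},\label{eq:main2}
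\end{align}
with constants that depend only on $\alpha$ and $\beta$. We are not aware of earlier instance-wise bounds for the Bures distance.

The approach comes from the work of Marteau and Math\'e \cite{MM} on signal detection in linear inverse problems. They base the test on the squared norm of a \emph{general} regularized reconstruction. They bound its errors through variances of that reconstruction, choose the regularization only afterwards, and pass from one norm to another by interpolation. We apply this plan to the map $Z\mapsto\sigma Z+Z\sigma$, whose inverse defines the Bures $\chi^2$-divergence. In place of $\sigma$ we allow a general operator $A$ commuting with it. The resulting statistic extends the $\chi^2$ observable of \cite{BOW}, and the freedom to choose weights plays the same role as in \cite{VV}. What is new is a variance bound free of the dimension, and a choice of $A$ that treats all parts of the spectrum at once.

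Section~\ref{sec:test} constructs the test for a general regularization. Section~\ref{sec:upper} specifies the regularization and bounds the radii from above. Matching lower bounds follow in Section~\ref{sec:lower}. In Section~\ref{sec:copies} we translate the result into numbers of copies and give examples. Two auxiliary inequalities are proved in the appendix.

\section{Construction and calibration of the test}\label{sec:test}

We estimate a weighted Hilbert--Schmidt norm of $\rho-\sigma$, together with the mass that $\rho$ puts on the small eigenvalues of $\sigma$. The null hypothesis is rejected when a combination of the two estimates is large.

\subsection{Notation and assumptions}

Throughout, $n\ge2$, $\alpha,\beta>0$ and $\theta:=1-\alpha-\beta>0$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide constants that depend only on $\alpha$ and $\beta$. We write $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_p$ for the Schatten norms.

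Fix an orthonormal eigenbasis $(e_i)$ of $\sigma$, with the positive eigenvalues in non-increasing order and the kernel listed last. Matrix entries $X_{ij}$ refer to this basis. Put
\[
\Lambda_k:=\sum_{i>k}\lambda_i,\qquad g_i:=(i\lambda_i^2)^{1/3},\qquad G_k:=\sum_{i\le k}g_i\qquad(k\ge0).
\]
Let $m\ge0$ be the number of eigenvalues with $\lambda_i\ge1/n$, and let $P$ be the projection onto $e_1,\dots,e_m$. We abbreviate $\Lambda:=\Lambda_m$ and $G:=G_m$. The role of the effective dimension is taken by
\[
\cN:=\sum_{i,j\le m}\frac{4\lambda_i\lambda_j}{(\lambda_i+\lambda_j)^2},\qquad m\le\cN\le m^2 .
\]
The rates in \eqref{eq:main1} and \eqref{eq:main2} are, up to a factor $2$,
\begin{equation}\label{eq:rates}
\omega:=\Lambda+\frac{G^{3/4}}{\sqrt n}\qquad\text{and}\qquad\eta:=\Lambda+\frac{\sqrt{\cN}}n .
\end{equation}
Note that $\eta\ge1/n$, since $\Lambda=1$ if $m=0$ and $\cN\ge1$ otherwise.

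Let $a=(a_i)$ be a family of numbers with $\inf_i a_i>0$. For a summable real family $x$ we let
\[
|x|_a^2:=\sum_{i,j}\frac{x_ix_j}{(a_i+a_j)^2}=\int_0^\infty u\Bigl(\sum_ix_ie^{-ua_i}\Bigr)^2du .
\]
The integral shows that $|\cdot|_a$ is a seminorm. It is monotone on non-negative families. Since $(a_i+a_j)^2\ge4a_ia_j$, it obeys
\begin{equation}\label{eq:l1}
|x|_a\le\frac12\sum_i\frac{|x_i|}{a_i}.
\end{equation}

\begin{de}[regularization]\label{de:reg}
A family $a$ of positive numbers is called a regularization if
\begin{enumerate}
\item $a_i=\eta$ for all $i>m$, and
\item $|\lambda|_a\le3$.
\end{enumerate}
We then let $A$ be the operator with $Ae_i=a_ie_i$. For a Hilbert--Schmidt operator $X$, the reconstruction $R(X)$ is the solution $Z$ of $AZ+ZA=X$, that is, $R(X)_{ij}=X_{ij}/(a_i+a_j)$.
\end{de}

\begin{lemma}\label{lem:A}
Every regularization satisfies $\sigma\le6A$ and $I\le6nA$.
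\end{lemma}
\begin{proof}
For $i\le m$ we have $\lambda_i/(2a_i)\le|\lambda|_a\le3$ and $1\le n\lambda_i$. For $i>m$ we have $a_i=\eta\ge\max\{\lambda_i,1/n\}$.
\end{proof}

Given a state $\rho$, we write $\Delta:=\rho-\sigma$ and
\begin{equation}\label{eq:qs}
Q:=\tr[\Delta R(\Delta)]=\sum_{i,j}\frac{|\Delta_{ij}|^2}{a_i+a_j},\qquad t:=\tr[\rho(I-P)] .
\end{equation}
Their normalized versions are $q:=nQ$ and $s:=t/\eta$.

\subsection{The test statistic and the first kind error}

For a bounded self-adjoint operator $V$ on $H^{\otimes n}$, measuring $V$ gives a real random variable with mean $\E_\rho V=\tr[\rho^{\otimes n}V]$. Its standard deviation $\sd_\rho(V)$ is a seminorm in $V$. Superscripts will indicate the tensor factors on which an operator acts.

Let $\mathsf S$ be the swap of the two factors of $H\otimes H$, and put
\[
K:=(A\otimes I+I\otimes A)^{-1}\,\mathsf S .
\]
This operator is bounded and self-adjoint. Computing traces in the product basis, we find for trace class operators $X,Y$ that
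\begin{equation}\label{eq:K}
\tr[(X\otimes Y)K]=\tr[XR(Y)],\qquad\tr[(\rho\otimes\rho)K^2]=|(\rho_{ii})_i|_a^2 .
\end{equation}
We center $K$ at a state $\pi$ by setting
\[
K_\pi:=K-R(\pi)\otimes I-I\otimes R(\pi)+\tr[\pi R(\pi)]\,I ,
\]
and we consider
\[
U:=\binom n2^{-1}\sum_{k<l}K_\sigma^{(k,l)} .
\]
The following lemma is an instance of the Hoeffding decomposition for quantum $U$-statistics, cf.~\cite{GB,BOW}.

\begin{lemma}\label{lem:hoeffding}
Let $Z:=R(\Delta)$. Then $\E_\rho U=Q$ and
\[
\sd_\rho^2(U)\le\frac4n\tr[\rho Z^2]+\frac2{n(n-1)}\,|(\rho_{ii})_i|_a^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:K} we have $\tr[\rho^{\otimes2}K_\sigma]=Q$ and $\tr[\rho^{\otimes2}K_\rho]=0$. With $Z_0:=Z-\tr[\rho Z]\,I$ it follows that $K_\sigma=K_\rho+Z_0\otimes I+I\otimes Z_0+Q\,I$. Hence
\begin{equation}\label{eq:hoeffding}
U-Q\,I=\frac2n\sum_kZ_0^{(k)}+\binom n2^{-1}\sum_{k<l}K_\rho^{(k,l)} .
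\end{equation}
By \eqref{eq:K}, the partial trace of $K$ against $\rho$ in either factor is $R(\rho)$. So every summand in \eqref{eq:hoeffding} vanishes when we take the partial trace against $\rho$ in any one factor on which it acts.

For two different summands $B,B'$ there is a factor on which exactly one of them acts. Tracing out this factor first gives $\E_\rho[BB']=0$. Therefore
\[
\sd_\rho^2(U)=\frac4n\tr[\rho Z_0^2]+\binom n2^{-1}\tr[\rho^{\otimes2}K_\rho^2].
\]
Clearly $\tr[\rho Z_0^2]\le\tr[\rho Z^2]$. The difference $K-K_\rho$ is a sum of operators acting on at most one factor, so it is orthogonal to $K_\rho$ by the same argument. Thus $\tr[\rho^{\otimes2}K_\rho^2]\le\tr[\rho^{\otimes2}K^2]$, and \eqref{eq:K} completes the proof.
\end{proof}

Both terms involve the unknown state. The next bound expresses them through $q$ and $s$ alone.

\begin{lemma}\label{lem:sd}
For every regularization and every state $\rho$,
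\[
\sd_\rho(nU)\le13+10\,q^{3/4}+s .
\]
\end{lemma}
\begin{proof}
From $\Delta=AZ+ZA$ we get $Q=2\tr[AZ^2]$. Lemma~\ref{lem:A} then gives
\[
\tr[\sigma Z^2]\le3Q,\qquad\norm Z^2\le\tr[Z^2]\le3nQ=3q .
\]
Since $ZAZ\ge0$, we also have $\tr[\Delta Z^2]=2\tr[ZAZ\cdot Z]\le\norm ZQ$. Altogether,
\begin{equation}\label{eq:first}
n\tr[\rho Z^2]\le q\,(3+\sqrt{3q}).
\end{equation}

For the second term, let $\delta_i:=|\Delta_{ii}|$ for $i\le m$ and $\delta_i:=0$ otherwise. Then $\rho_{ii}\le\lambda_i+\delta_i$ for $i\le m$, and $\sum_{i>m}\rho_{ii}/a_i=s$. The triangle inequality and \eqref{eq:l1} yield
\[
|(\rho_{ii})_i|_a\le3+|\delta|_a+s/2 .
\]
For $i,j\le m$ we have $1\le n^2\lambda_i\lambda_j$, so that
\[
\frac{a_ia_j}{(a_i+a_j)^4}\le\frac1{4(a_i+a_j)^2}\le\frac{n^2}4\,\frac{\lambda_i\lambda_j}{(a_i+a_j)^2}.
\]
By the Cauchy--Schwarz inequality over the pairs $(i,j)$,
\[
|\delta|_a^2\le\Bigl(\sum_{i\le m}\frac{\delta_i^2}{a_i}\Bigr)\Bigl(\sum_{i,j\le m}\frac{a_ia_j}{(a_i+a_j)^4}\Bigr)^{1/2}\le2Q\cdot\frac n2\,|\lambda|_a\le3q .
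\]
We insert this and \eqref{eq:first} into Lemma~\ref{lem:hoeffding}, and use $2n/(n-1)\le4$. This gives
\[
\sd_\rho(nU)\le2\sqrt{q(3+\sqrt{3q})}+2\bigl(3+\sqrt{3q}+s/2\bigr)\le6+7\sqrt q+3q^{3/4}+s .
\]
It remains to note that $\sqrt q\le1+q^{3/4}$.
\end{proof}

We now add a term that counts the copies found outside the range of $P$. With $L:=2/\sqrt\beta$, let
\[
V:=nU+\frac L{n\eta}\sum_{k=1}^n(I-P)^{(k)} .
\]
The sum is binomial with parameters $n$ and $t$, and $n\eta\ge1$. Hence Lemma~\ref{lem:sd} implies
\begin{equation}\label{eq:V}
\E_\rho V=q+Ls,\qquad\sd_\rho(V)\le13+10\,q^{3/4}+s+L\sqrt s .
\end{equation}
The test measures $V$ and rejects for large outcomes:
\begin{equation}\label{eq:test}
\Phi_a:=\mathbf 1_{(c_\ast,\infty)}(V),\qquad c_\ast:=L+(14+L)/\sqrt\alpha .
\end{equation}

\begin{proposition}\label{pro:level}
The test $\Phi_a$ has level $\alpha$.
\end{proposition}
\begin{proof}
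For $\rho=\sigma$ we have $q=0$ and $s=\Lambda/\eta\le1$. By \eqref{eq:V}, the mean of $V$ is at most $L$ and its standard deviation is at most $14+L$. Chebyshev's inequality gives the claim.
\end{proof}

\subsection{The second kind error}

The power is controlled by the same two quantities.

\begin{proposition}\label{pro:power}
There is a constant $C_{\alpha,\beta}$ such that, for every regularization,
\[
q+s\ge C_{\alpha,\beta}\quad\text{implies}\quad\tr[\rho^{\otimes n}\Phi_a]\ge1-\beta .
\]
\end{proposition}
\begin{proof}
By Chebyshev's inequality it suffices that $\E_\rho V-c_\ast>\beta^{-1/2}\sd_\rho(V)$. In view of \eqref{eq:V} and $\beta^{-1/2}=L/2$, this holds if
\[
\bigl(q-5Lq^{3/4}\bigr)+\frac L2\bigl(s-L\sqrt s\bigr)>c_\ast+\frac{13L}2 .
\]
Each bracket is bounded from below and tends to infinity with its variable. So the inequality holds once $q+s$ exceeds a number depending only on $\alpha$ and $\beta$.
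\end{proof}

\section{Determining the separation radius}\label{sec:upper}

Proposition~\ref{pro:power} describes the detectable states in terms of $Q$ and $t$, whereas \eqref{eq:problem} uses other distances. We first relate these quantities and then choose the regularization.

\subsection{Interpolation inequalities}

The following bounds are truncated forms of the known comparisons of the trace and Bures distances with $\chi^2$-divergences, cf.~\cite{TKRWV,BOW}.

\begin{lemma}\label{lem:interpol}
For every regularization and every state $\rho$,
\begin{align}
\norm{\Delta}_1&\le\Bigl(2\Bigl(\sum_{i\le m}a_i+m\eta\Bigr)Q\Bigr)^{1/2}+t+\Lambda,\label{eq:int1}\\
\DB^2(\rho,\sigma)&\le2\sum_{i,j\le m}\frac{|\Delta_{ij}|^2}{\lambda_i+\lambda_j}+t+\Lambda .\label{eq:int2}
\end{align}
\end{lemma}
\begin{proof}
Write $\Delta=\Delta'+(I-P)\Delta(I-P)$. The last operator has trace norm at most $t+\Lambda$. Let $M:=\operatorname{sign}(\Delta')$. By the Cauchy--Schwarz inequality,
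\[
\norm{\Delta'}_1^2=\Bigl(\sum_{\min(i,j)\le m}M_{ji}\Delta_{ij}\Bigr)^2\le2Q\sum_{\min(i,j)\le m}a_i|M_{ij}|^2 .
\]
The rows and columns of $M$ have norm at most one. So the terms with $i\le m$ contribute at most $\sum_{i\le m}a_i$ to the last sum. Those with $j\le m<i$ contribute at most $m\eta$. This proves \eqref{eq:int1}.

If $m=0$, then $t+\Lambda=2$ and \eqref{eq:int2} is trivial. Otherwise, let $\sigma_1$ and $\rho_1$ be the compressions of $\sigma$ and $\rho$ to the range of $P$. There $\sigma_1$ is invertible, and
\[
T:=\sigma_1^{-1/2}\bigl(\sigma_1^{1/2}\rho_1\sigma_1^{1/2}\bigr)^{1/2}\sigma_1^{-1/2}\ge0
\]
satisfies $T\sigma_1T=\rho_1$. Moreover, $F(\rho,\sigma)\ge\norm{\sqrt\rho\sqrt\sigma P}_1=\tr[T\sigma_1]$. Hence
\[
\DB^2(\rho,\sigma)\le t+\Lambda+b,\qquad b:=\tr[(T-I)^2\sigma_1].
\]
Put $X:=(T-I)(T+I)^{-1}$. Then $\tr[X(\rho_1-\sigma_1)]=\tr[X(T^2-I)\sigma_1]=b$, and $X^2\le(T-I)^2$. Therefore
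\[
b^2\le\sum_{i,j\le m}\frac{|\Delta_{ij}|^2}{\lambda_i+\lambda_j}\cdot2\tr[\sigma_1X^2]\le2b\sum_{i,j\le m}\frac{|\Delta_{ij}|^2}{\lambda_i+\lambda_j},
\]
which gives \eqref{eq:int2}.
\end{proof}

\subsection{Choosing the regularization}

Inequality \eqref{eq:int2} calls for weights proportional to $\lambda_i$, and \eqref{eq:int1} calls for weights with a small sum. Both demands can be met at once. We let
\begin{equation}\label{eq:weights}
a_i:=\min\bigl\{\sqrt{\cN}\,\lambda_i,\ \sqrt G\,g_i\bigr\}\quad(i\le m),\qquad a_i:=\eta\quad(i>m).
\end{equation}

\begin{lemma}\label{lem:weights}
The family \eqref{eq:weights} is a regularization.
\end{lemma}
\begin{proof}
We split $\lambda=\lambda'+\lambda''+\lambda'''$. The first part is supported on the indices $i\le m$ with $a_i=\sqrt{\cN}\lambda_i$, the second on the other indices $i\le m$, and the third on $i>m$. The definition of $\cN$ gives $|\lambda'|_a\le1/2$, and \eqref{eq:l1} gives $|\lambda'''|_a\le\Lambda/(2\eta)\le1/2$.

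For the second part we use $\lambda_i=g_i^{3/2}i^{-1/2}$ and $g_i^{3/2}g_j^{1/2}\le(g_i+g_j)^2$. This yields
\[
|\lambda''|_a^2\le\frac2G\sum_{i\le j\le m}\frac{(g_ig_j)^{3/2}}{\sqrt{ij}\,(g_i+g_j)^2}\le\frac2G\sum_{j\le m}\frac{g_j}{\sqrt j}\sum_{i\le j}\frac1{\sqrt i}\le4 .
\]
The triangle inequality gives $|\lambda|_a\le3$.
\end{proof}

We can now state the first half of the main result.

\begin{thm}\label{thm:upper}
Let $\Phi_a$ be the test \eqref{eq:test} with the regularization \eqref{eq:weights}. It has level $\alpha$, and every state $\rho$ with $\tr[\rho^{\otimes n}\Phi_a]<1-\beta$ satisfies
\[
\norm{\rho-\sigma}_1\lesssim\omega\qquad\text{and}\qquad\DB^2(\rho,\sigma)\lesssim\eta .
\]
\end{thm}
\begin{proof}
The level is given by Proposition~\ref{pro:level}. By Proposition~\ref{pro:power}, such a state has $Q\lesssim1/n$ and $t\lesssim\eta$. Since $a_i\le\sqrt{\cN}\lambda_i$ for $i\le m$, inequality \eqref{eq:int2} gives
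\[
\DB^2(\rho,\sigma)\le2\sqrt{\cN}\,Q+t+\Lambda\lesssim\eta .
\]
Since $\sum_{i\le m}a_i\le G^{3/2}$, inequality \eqref{eq:int1} gives
\[
\norm{\rho-\sigma}_1\lesssim\frac{G^{3/4}}{\sqrt n}+\sqrt{\frac{m\eta}n}+\eta .
\]
Finally, $G\ge n^{-2/3}\sum_{i\le m}i^{1/3}\ge\frac34n^{-2/3}m^{4/3}$. This shows that $m/n\lesssim\omega$, and hence that $\eta\le\Lambda+m/n\lesssim\omega$.
\end{proof}

\section{Bounding the separation radius from below}\label{sec:lower}

We use the following standard properties of the fidelity, see \cite{FvdG} and \cite[Ch.~9]{NC}. They hold in any separable Hilbert space. The function $F$ is jointly concave, it is multiplicative under tensor products, and
\begin{equation}\label{eq:fvdg}
1-F(\rho,\sigma)\le\tfrac12\norm{\rho-\sigma}_1\le\sqrt{1-F(\rho,\sigma)^2}.
\end{equation}
Moreover, $\DB$ is a metric, and for every orthonormal basis $(v_k)$,
\begin{equation}\label{eq:hell}
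\DB^2(\rho,\sigma)\ge\sum_k\Bigl(\sqrt{\langle v_k,\rho v_k\rangle}-\sqrt{\langle v_k,\sigma v_k\rangle}\Bigr)^2 .
\end{equation}
The left inequality in \eqref{eq:fvdg} shows that $r_1\ge\rB^2$.

\subsection{Three families of alternatives}

All bounds rest on one observation. Suppose that a random state $\rho$ satisfies
\begin{equation}\label{eq:close}
\norm{\E\rho^{\otimes n}-\sigma^{\otimes n}}_1\le\theta .
\end{equation}
Then every level-$\alpha$ test has average power at most $\alpha+\theta/2<1-\beta$. Thus the minimax radius is at least the smallest distance from $\sigma$ to a realization of $\rho$. We begin with deterministic alternatives.

\begin{lemma}\label{lem:two}
We have $\rB^2\gtrsim1/n$. If $m\ge1$, then $r_1\gtrsim\sqrt{\lambda_1/n}$.
\end{lemma}
\begin{proof}
By \eqref{eq:fvdg} and multiplicativity,
\[
\norm{\rho^{\otimes n}-\sigma^{\otimes n}}_1\le2\sqrt{1-F(\rho,\sigma)^{2n}}\le2\sqrt n\,\DB(\rho,\sigma).
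\]
So \eqref{eq:close} holds whenever $\DB^2(\rho,\sigma)\le\theta^2/(4n)$. Along the segment from $\sigma$ to $e_2e_2^\ast$, the function $\DB^2(\cdot,\sigma)$ varies continuously from $0$ to $2(1-\sqrt{\lambda_2})>1/4$. It therefore takes the value $\theta^2/(4n)$, which proves the first claim.

For the second claim, choose $\phi\in(0,\pi/2)$ with $\sin^2\phi=\theta^2/(8n\lambda_1)$. Let $v:=\cos\phi\,e_1+\sin\phi\,e_2$ and $\rho:=\sigma+\lambda_1(vv^\ast-e_1e_1^\ast)$. Joint concavity gives $F(\rho,\sigma)\ge1-\lambda_1+\lambda_1\cos\phi$, so that $\DB^2(\rho,\sigma)\le2\lambda_1\sin^2\phi=\theta^2/(4n)$. On the other hand, $\norm{\rho-\sigma}_1=2\lambda_1\sin\phi=\theta\sqrt{\lambda_1/(2n)}$.
\end{proof}

For random alternatives we use the quantum form of the Ingster--Suslina method \cite{IS} introduced in \cite{OWa}. It is recalled in Lemma~\ref{lem:IS}. It shows that $\rho=\sigma+\Delta$ satisfies \eqref{eq:close} if
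\begin{equation}\label{eq:kappa}
\E e^{n\zeta}\le e^\kappa,\qquad\kappa:=\log(1+\theta^2)<1,\qquad\zeta:=\sum_{i,j}\frac{\Delta_{ij}\Delta'_{ji}}{\sqrt{\lambda_i\lambda_j}},
\end{equation}
where $\Delta'$ is an independent copy of $\Delta$.

As in \cite{CLO,OWa}, we group the eigenvalues into levels and perturb each level separately. For $l\in\mathbb Z$ let
\[
\mu_l:=2^l/n,\qquad I_l:=\{i:\ \mu_l\le\lambda_i<2\mu_l\},\qquad d_l:=\#I_l .
\]
The levels $l\ge0$ cover exactly the indices $i\le m$.

\begin{lemma}\label{lem:blocks}
Let $\mathcal L$ be a finite set of levels with $d_l\ge2$. Let $0\le x_l\le2^l$ satisfy $\sum_{l\in\mathcal L}x_l^2\le\kappa/2$. Then
\[
r_1\ge\frac2{3\sqrt n}\sum_{l\in\mathcal L}d_l\sqrt{x_l\mu_l},\qquad\rB^2\ge\frac1{15n}\sum_{l\in\mathcal L}d_lx_l .
\]
\end{lemma}
\begin{proof}
Put $p_l:=\lfloor d_l/2\rfloor\ge d_l/3$ and $\delta_l:=\sqrt{x_l\mu_l/n}\le\mu_l$. Choose disjoint sets $J_l,J_l'\subset I_l$ of size $p_l$. Let $\Delta$ be the direct sum of the blocks
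\[
\delta_l\begin{pmatrix}0&W_l\\W_l^\ast&0\end{pmatrix}\quad\text{on the indices }J_l\cup J_l',
\]
where the $W_l$ are independent Haar unitaries of size $p_l$. Each block has the eigenvalues $\pm\delta_l$, with multiplicity $p_l$ each. So $\sigma+\Delta$ is a state. We have
\[
n\zeta=\sum_{l\in\mathcal L}2n\delta_l^2\operatorname{Re}\sum_{i\in J_l,\,j\in J_l'}\frac{(W_l)_{ij}\overline{(W_l')_{ij}}}{\sqrt{\lambda_i\lambda_j}} .
\]
Given $\Delta'$, the $l$-th term has the form $\operatorname{Re}\tr[W_lB_l]$ with $\norm{B_l}_2^2\le4x_l^2p_l$. Lemma~\ref{lem:haar} gives $\E e^{n\zeta}\le\exp(2\sum_lx_l^2)$, so \eqref{eq:kappa} holds.

Every realization has $\norm\Delta_1=\sum_l2p_l\delta_l$, which proves the first bound. For the second, apply \eqref{eq:hell} in a basis that diagonalizes each block of $\Delta$. For a basis vector $v$ in block $l$, the number $y=\langle v,\sigma v\rangle$ lies in $[\mu_l,2\mu_l]$. Hence
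\[
\bigl(\sqrt{y\pm\delta_l}-\sqrt y\bigr)^2\ge\frac{\delta_l^2}{(\sqrt3+\sqrt2)^2\mu_l}\ge\frac{x_l}{10n},
\]
and there are $2p_l\ge2d_l/3$ such vectors.
\end{proof}

Levels that contain a single eigenvalue call for a diagonal perturbation.

\begin{lemma}\label{lem:single}
If $k:=\#\{l\ge0:\ d_l=1\}$, then $\rB^2\gtrsim\sqrt k/n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:two} we may assume that $k\ge2$. Let $J$ consist of the $k$ indices in these levels, and put $i_0:=\min J$ and $x:=\kappa/(16\sqrt k)$. With independent random signs $\xi_i$, let $\Delta$ be diagonal with
\[
\Delta_{ii}:=\xi_i\sqrt{x\lambda_i/n}\quad(i\in J\setminus\{i_0\}),\qquad\Delta_{i_0i_0}:=-\sum_{i\in J\setminus\{i_0\}}\Delta_{ii},
\]
and all other entries zero. The indices in $J$ lie in different levels, so
\[
|\Delta_{i_0i_0}|\le\sqrt{x\lambda_{i_0}/n}\,\sum_{j\ge0}2^{-j/2}\le\tfrac72\sqrt{x\lambda_{i_0}/n}.
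\]
Since $x\le1/16$ and $\lambda_i\ge1/n$ on $J$, we get $|\Delta_{ii}|\le\lambda_i$ for all $i$. Thus $\sigma+\Delta$ is a state.

Moreover $n\zeta\le x\sum_i\xi_i\xi_i'+13x$, and hence $\E e^{n\zeta}\le\exp(kx^2/2+13x)\le e^\kappa$. Finally, \eqref{eq:hell} in the basis $(e_i)$ shows that $\DB^2(\sigma+\Delta,\sigma)\ge(k-1)x/(6n)$.
\end{proof}

\subsection{The minimax radii}

It remains to compare $\cN$ and $G$ with sums over levels.

\begin{lemma}\label{lem:levels}
With $z_l:=(d_l^2\mu_l)^{2/3}$ we have
\[
\cN\le24\sum_{l\ge0}d_l^2,\qquad G\le15\sum_{l\ge0}z_l .
\]
\end{lemma}
\begin{proof}
For $i\in I_l$ and $j\in I_{l'}$, the corresponding term of $\cN$ is at most $8\cdot2^{-|l-l'|}$. The first bound follows from $2d_ld_{l'}\le d_l^2+d_{l'}^2$.

For $i\in I_l$ we have $i^{1/3}\le(\sum_{l'\ge l}d_{l'})^{1/3}\le\sum_{l'\ge l}d_{l'}^{1/3}$. Therefore
\[
G\le2^{2/3}\sum_{0\le l\le l'}d_l\,\mu_l^{2/3}\,d_{l'}^{1/3}=2^{2/3}\sum_{0\le l\le l'}z_l^{3/4}z_{l'}^{1/4}\,2^{-(l'-l)/6}.
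\]
Now use $z_l^{3/4}z_{l'}^{1/4}\le\frac34z_l+\frac14z_{l'}$ and $2^{2/3}/(1-2^{-1/6})\le15$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\sigma$ be any state on a separable Hilbert space of dimension at least two, and let $n\ge2$. With $\omega$ and $\eta$ as in \eqref{eq:rates}, the minimax separation radii satisfy
\[
r_1\asymp\omega\qquad\text{and}\qquad\rB^2\asymp\eta .
\]
The constants depend only on $\alpha$ and $\beta$. The test of Theorem~\ref{thm:upper} attains both bounds.
\end{thm}
\begin{proof}
The upper bounds are Theorem~\ref{thm:upper}. For the lower bounds we make three choices in Lemma~\ref{lem:blocks}.

First take $x_l:=\sqrt\kappa\,2^l$ on finite sets of negative levels with $d_l\ge2$. This is allowed, because $\sum_{l<0}4^l=1/3$. Exhausting these levels gives
\[
\rB^2\gtrsim\sum_{l<0,\ d_l\ge2}d_l\mu_l\ge\frac12\Bigl(\Lambda-\frac2n\Bigr),
\]
since the negative levels with $d_l=1$ carry mass at most $2/n$. Together with Lemma~\ref{lem:two} this yields $r_1\ge\rB^2\gtrsim\Lambda$. If $m=0$, the proof is complete.

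Let $m\ge1$ and $\mathcal L:=\{l\ge0:\ d_l\ge2\}$. On these levels the constraint $x_l\le2^l$ follows from $\sum_lx_l^2\le\kappa/2$. Taking $x_l$ proportional to $d_l$, with $\sum_lx_l^2=\kappa/2$, gives
\[
\rB^2\gtrsim\frac1n\Bigl(\sum_{l\in\mathcal L}d_l^2\Bigr)^{1/2}.
\]
Lemma~\ref{lem:single} accounts for the levels with $d_l=1$. Thus $\rB^2\gtrsim\sqrt{\cN}/n$ by Lemma~\ref{lem:levels}.

Finally, take $x_l$ proportional to $\sqrt{z_l}$, with the same normalization. Since $d_l\sqrt{\mu_l}=z_l^{3/4}$, we obtain
\[
r_1\gtrsim\frac1{\sqrt n}\Bigl(\sum_{l\in\mathcal L}z_l\Bigr)^{3/4}.
\]
The levels with $d_l=1$ have $z_l=\mu_l^{2/3}$ and $\mu_l\le\lambda_1$, so these $z_l$ sum to at most $3\lambda_1^{2/3}$. They are accounted for by Lemma~\ref{lem:two}. Thus $r_1\gtrsim G^{3/4}/\sqrt n$ by Lemma~\ref{lem:levels}.
\end{proof}

\section{Relating the radius and the number of copies}\label{sec:copies}

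\subsection{The number of copies in trace distance}

Earlier results are stated for a prescribed accuracy. Let $n^\ast(\sigma,\epsilon)$ be the least $n\ge2$ for which some level-$\alpha$ test has power at least $1-\beta$ at all states with $\norm{\rho-\sigma}_1\ge\epsilon$. To find this number, we check that cutting the spectrum at $1/n$ is as good as any other cut.

\begin{lemma}\label{lem:cut}
For every $k\ge0$ we have $\omega\le4\bigl(\Lambda_k+G_k^{3/4}/\sqrt n\bigr)$.
\end{lemma}
\begin{proof}
Let $k\ge m$, so that $G\le G_k$. For $i\le k$ we have $G_k\ge\frac34\lambda_i^{2/3}i^{4/3}$, and hence $\lambda_i\le2G_k^{3/2}i^{-2}$. Therefore
\[
\Lambda-\Lambda_k\le\int_0^\infty\min\Bigl\{\frac1n,\frac{2G_k^{3/2}}{y^2}\Bigr\}\,dy\le\frac{3G_k^{3/4}}{\sqrt n},
\]
and the claim follows.

Let $k<m$, so that $\Lambda\le\Lambda_k$. Since $g_i\le2^{1/3}g_{\lceil i/2\rceil}$, the indices $i\le2k$ contribute at most $2^{4/3}G_k$ to $G$. For $2k<i\le m$ we have $i\le2(i-k)\le2n\Lambda_k$ and $\lambda_i^{2/3}\le n^{1/3}\lambda_i$. These indices contribute at most $2^{1/3}n^{2/3}\Lambda_k^{4/3}$. Thus $G^{3/4}\le2G_k^{3/4}+2^{1/4}\sqrt n\,\Lambda_k$, which completes the proof.
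\end{proof}

\begin{corollary}\label{cor:copies}
For $\epsilon>0$ let $k(\epsilon):=\min\{k\ge0:\ \Lambda_k\le\epsilon\}$ and
\[
\Psi_\sigma(\epsilon):=\frac1{\epsilon^2}\Bigl(\sum_{i\le k(\epsilon)}(i\lambda_i^2)^{1/3}\Bigr)^{3/2}.
\]
There are constants $c,C>0$, depending only on $\alpha$ and $\beta$, such that
\[
\Psi_\sigma(C\epsilon)\le n^\ast(\sigma,\epsilon)\le2+\Psi_\sigma(c\epsilon).
\]
\end{corollary}
\begin{proof}
If $n\ge\Psi_\sigma(c\epsilon)$, then Lemma~\ref{lem:cut} with $k=k(c\epsilon)$ gives $\omega\le8c\epsilon$. For small $c$, Theorem~\ref{thm:main} yields $r_1<\epsilon$.

Conversely, for $n=n^\ast(\sigma,\epsilon)$ we have $r_1\le\epsilon$, and hence $\omega\le C\epsilon$. This implies both $m\ge k(C\epsilon)$ and $n\ge G^{3/2}/(C\epsilon)^2$.
\end{proof}

\begin{remark}
The quantity $G_k^{3/2}$ is the Lorentz quasi-norm $\ell^{1/2,2/3}$ of $(\lambda_i)_{i\le k}$. It takes the place of the $\ell^{2/3}$ norm in \cite{VV}, where the truncation levels of the two bounds also differ by a constant factor. It compares with the quantity in \cite{OWa} as
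\[
G_k^{3/2}\le\Bigl(\sum_{i\le k}\sqrt{\lambda_i}\Bigr)^2\le G_k^{3/2}\sqrt{1+\log k}.
\]
The first inequality follows from $i\sqrt{\lambda_i}\le\sum_{j\le k}\sqrt{\lambda_j}$. The second is H\"older's inequality applied to $\sqrt{\lambda_i}=g_i^{3/4}i^{-1/4}$. So a mass of order $\epsilon$ may be removed in the upper bound as well, and no logarithmic factor is needed there.
\end{remark}

We illustrate the results with three kinds of spectra. In the last two, the constants also depend on the assumed decay.

\begin{xmpl}[flat spectrum]
Let $\sigma$ have $d$ eigenvalues equal to $1/d$, and let $n\ge d$. Then $\cN=d^2$ and $G\asymp d^{2/3}$, so that $r_1\asymp\rB\asymp\sqrt{d/n}$. This agrees with \cite{OW,BOW}.
\end{xmpl}

\begin{xmpl}[polynomial decay]
Let $\lambda_i\asymp i^{-b}$ with $b>1$. Then $m\asymp n^{1/b}$ and $\cN\asymp m^2$ for large $n$. We find $\rB^2\asymp n^{-1+1/b}$ and
\[
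r_1\asymp\begin{cases}n^{-1+1/b},&1<b<2,\\ n^{-1/2}(\log n)^{3/4},&b=2,\\ n^{-1/2},&b>2.\end{cases}
\]
For $b=3/2$ the number of copies is of order $\epsilon^{-3}$, while removing only a mass $\epsilon^2$ leads to $\epsilon^{-4}$. For $b=2$ it is of order $\epsilon^{-2}\log^{3/2}(1/\epsilon)$, while the sum of square roots gives $\epsilon^{-2}\log^2(1/\epsilon)$. Hence that sum does not describe the number of copies up to constants.
\end{xmpl}

\begin{xmpl}[exponential decay]
A thermal state of a harmonic oscillator has $\lambda_i\asymp e^{-\gamma i}$ with $\gamma>0$. Here $\cN\asymp m\asymp\log n$, $\Lambda\lesssim1/n$, and $G$ is bounded. Thus $r_1\asymp n^{-1/2}$ and $\rB^2\asymp\sqrt{\log n}/n$.
\end{xmpl}

\subsection{Discussion}

The Bures radius can be written without a cut. Consider the effective dimension of Tikhonov type
\[
\cN_\sigma(\tau):=\tr\bigl[(\sigma\otimes\sigma)(\sigma\otimes I+I\otimes\sigma+\tau I)^{-2}\bigr].
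\]
With $a_i=\lambda_i+1/(2n)$ we have $\cN_\sigma(1/n)=|\lambda|_a^2$. The parts of $\lambda$ on $i\le m$ and on $i>m$ have seminorms of order $\sqrt{\cN}$ and $n\Lambda$, respectively. Hence
\[
\rB^2\asymp\frac{\sqrt{\cN_\sigma(1/n)}}n .
\]
The effective dimension thus enters through its square root, as it does for Gaussian inverse problems in \cite{MM}.

Bounds without logarithmic factors also identify the states that can be certified at the parametric rate. By Theorem~\ref{thm:main} and Lemma~\ref{lem:cut}, we have $r_1=O(n^{-1/2})$ if and only if $\sum_i(i\lambda_i^2)^{1/3}<\infty$. This is strictly weaker than $\tr\sqrt\sigma<\infty$, as $\lambda_i\asymp i^{-2}\log^{-2}(i+1)$ shows.

Our test measures all $n$ copies jointly, and we make no claim about the size of a circuit implementing it. The corresponding problem for measurements of single copies \cite{CLO,CHLL} is not addressed here.

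\appendix
\section{Inequalities for random states and random unitaries}

The first lemma is essentially the method of \cite{OWa}. We include a proof that is valid in infinite dimension.

\begin{lemma}\label{lem:IS}
Let $H_\ast$ be spanned by finitely many $e_i$ with $\lambda_i>0$. Let $\Delta$ be a random self-adjoint operator supported on $H_\ast$ such that $\sigma+\Delta$ is a state. With $\zeta$ as in \eqref{eq:kappa},
\[
\norm{\E(\sigma+\Delta)^{\otimes n}-\sigma^{\otimes n}}_1^2\le\E e^{n\zeta}-1 .
\]
\end{lemma}
\begin{proof}
Put $Y:=\sqrt\sigma+\sigma^{-1/4}\Delta\sigma^{-1/4}$, with the inverse taken on $H_\ast$, and define $Y'$ from $\Delta'$ in the same way. These operators are positive and Hilbert--Schmidt. Since $\tr\Delta=0$, we have $\tr[Y\sqrt\sigma]=1$ and $\tr[YY']=1+\zeta$. In particular $1+\zeta\ge0$.

With $\Sigma:=\sigma^{\otimes n}$, the operator to be bounded equals $\Sigma^{1/4}(\E Y^{\otimes n}-\Sigma^{1/2})\Sigma^{1/4}$. As $\Vert\Sigma^{1/4}\Vert_4=1$, H\"older's inequality bounds its squared trace norm by
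\[
\bigl\Vert\E Y^{\otimes n}-\Sigma^{1/2}\bigr\Vert_2^2=\E(1+\zeta)^n-1\le\E e^{n\zeta}-1 .\qedhere
\]
\end{proof}

The second lemma uses the comparison of unitary and Gaussian matrices from \cite{MP}.

\begin{lemma}\label{lem:haar}
For a Haar unitary $W$ of size $p$ and a $p\times p$ matrix $B$,
\[
\E\exp\bigl(\operatorname{Re}\tr[WB]\bigr)\le\exp\bigl(\norm B_2^2/(2p)\bigr).
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ have independent standard complex Gaussian entries. In the polar decomposition $\Gamma=W|\Gamma|$, the factor $W$ is Haar distributed and independent of $|\Gamma|$. By unitary invariance, $\E|\Gamma|=\gamma I$ for some $\gamma>0$.

We have $\E\tr|\Gamma|^2=p^2$ and $\E\tr|\Gamma|^4=2p^3$. H\"older's inequality gives $p^2\le(p\gamma)^{2/3}(2p^3)^{1/3}$, that is, $\gamma^2\ge p/2$. Since $\E[\Gamma\mid W]=\gamma W$, Jensen's inequality yields
\[
\E\exp\bigl(\operatorname{Re}\tr[WB]\bigr)\le\E\exp\bigl(\gamma^{-1}\operatorname{Re}\tr[\Gamma B]\bigr)=\exp\bigl(\norm B_2^2/(4\gamma^2)\bigr),
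\]
and the claim follows.
\end{proof}

\end{document}
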